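\documentclass[11pt,leqno]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem,mathptmx}
\usepackage[margin=1.05in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\op}[1]{\operatorname{#1}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\A}{{\mathbb A}}
\newcommand{\aone}{{\mathbb A}^1}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\bM}{{\mathbf M}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{thmintro}{Theorem}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{remintro}[thmintro]{Remark}
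\numberwithin{equation}{subsection}

\begin{document}
\title{{\bf Smoothing cycles on affine varieties}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The smoothing problem of Borel and Haefliger asks whether algebraic cycles can be moved to combinations of smooth subvarieties. We solve it with rational coefficients for smooth affine varieties, in all dimensions and codimensions, over every infinite field that is not formally real. More precisely, a fixed multiple of each cycle of codimension $n$ is the top Chern class of a vector bundle of rank $n$. The method also shows that, in a Noetherian algebra over a field that is not formally real, a local complete intersection ideal with free conormal module and torsion class in $K_0$ is a set-theoretic complete intersection.
\end{abstract}

\section{Introduction}
Let $X$ be a smooth variety of dimension $d$ over a field $k$. A class in $CH^n(X)$ is \emph{smoothable} if it is an integral combination of classes of smooth closed subvarieties. The question whether every class is smoothable goes back, in its homological form, to Borel and Haefliger \cite[5.17]{BH}. Hartshorne, Rees and Thomas \cite{HRT} found a class on a Grassmannian that is not, so one asks instead whether every class has a smoothable multiple (see, e.g., \cite[\S 1.1]{MaVe}).

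Kleiman proved this for quasi-projective $X$ over an algebraically closed field when $d\le 2n+1$ \cite[Theorem 5.8]{Kleiman}. He represents Chern classes by degeneracy loci, and these acquire singularities when $d$ is larger. We remove the bound on $d$ for affine $X$.

Call a commutative ring \emph{non-real} if it contains a field and $-1$ is a sum of squares in it. Algebras over an algebraically closed field, a $p$-adic field or a field of positive characteristic are non-real. So are coordinate rings of real varieties without real points.

\begin{thmintro}[See Theorem~\ref{thm:smoothing}]
\label{intro:smoothing}
Let $X$ be a smooth affine $k$-scheme of pure dimension $d$ whose coordinate ring is non-real. There is an integer $m>0$ such that the following statements hold for $2\le n\le d$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item Given $\alpha_i\in CH^i(X)$ for $2\le i\le n$, there is a vector bundle $V$ of rank $n$ on $X$ with trivial determinant and $c_i(V)=m\alpha_i$.
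\item If $k$ is infinite and $\alpha\in CH^n(X)$, then $m\alpha$ is the class of a smooth closed subscheme of $X$.
\end{enumerate}
In particular, if $k$ is infinite, then $CH^*(X)\otimes\Q$ is spanned by smooth closed subvarieties.
\end{thmintro}

The proof is by obstruction theory in the $\aone$-homotopy category. A theorem of Asok, Fasel and Hopkins \cite{AFH} implies that the obstructions to constructing $V$ are torsion. We then kill them by passing to multiples, as Thom did to realize multiples of homology classes by submanifolds \cite{Thom}. In topology this step uses finiteness of homotopy groups, whereas we have no bound on the exponents of our obstruction groups. We use James's reduced product construction to make each obstruction a polynomial function of the multiple, and then no such bound is needed.

The same argument can be used to trivialize vector bundles, and this has consequences for the number of equations defining a subvariety.

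\begin{thmintro}[See Theorem~\ref{thm:stci}]
\label{intro:stci}
Let $A$ be a non-real Noetherian ring, and let $I\subset A$ be a local complete intersection ideal of height $n\ge2$ such that $I/I^2$ is a free $A/I$-module. If $[A/I]$ is torsion in $K_0(A)$, then $I$ is a set-theoretic complete intersection: there are $f_1,\ldots,f_n\in A$ with $\sqrt I=\sqrt{(f_1,\ldots,f_n)}$.
\end{thmintro}

For smooth subvarieties of smooth affine varieties this yields a necessary and sufficient condition in the Chow group (Corollary~\ref{cor:criterion}).

\begin{remintro}
For smooth projective varieties in characteristic $0$, every class is smoothable when $d<2n$. This is due to Hironaka for cycles of dimension at most $3$ \cite{Hironaka} and to Koll\'ar and Voisin in general \cite{KV}; see \cite{Benoist} for a survey. Localization in $\aone$-homotopy theory was used to construct bundles of small rank on particular affine varieties in \cite{AFH2}.

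Theorem~\ref{intro:stci} for polynomial rings over a field is due to Boraty\'nski \cite{Boratynski}. His proof uses that all projective modules over such rings are free. For general $A$, his construction only exhibits an ideal with radical $\sqrt I$ as a quotient of a \emph{stably} free module of rank $n$ (see \cite[Theorem 2.2]{Murthy}). Zeng asked whether the conclusion of Theorem~\ref{intro:stci} holds for Noetherian rings of dimension $n+1$ \cite[Question 1.1]{Zeng}. In that dimension he obtained it for odd $n\ge5$, for certain polynomial algebras, and for smooth affine $\C$-algebras with $n\ge 3$. Theorem~\ref{intro:stci} answers his question for all non-real rings, and puts no restriction on the dimension.
\end{remintro}

Both Theorem~\ref{intro:smoothing}(1) and Theorem~\ref{intro:stci} fail for certain smooth real fourfolds with real points (Section~\ref{ss:real}). We do not know whether Theorem~\ref{intro:smoothing}(2) holds in the presence of real points. Affineness is essential to the method, and we make no claim about projective varieties.

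\section{Lifting multiples of motivic cohomology classes}
Fix an integer $n\ge2$ and a prime field $k_0$. If $k_0$ is finite, put $B=\Spec k_0$. If $k_0=\Q$, fix $s\ge1$ and put
\[
B=\Spec\Q[u_1,\ldots,u_s]/(1+u_1^2+\cdots+u_s^2).
\]
The $k_0$-scheme $B$ is smooth and affine, and the spectrum of any non-real ring maps to some such $B$.

Section~\ref{ss:chern} sets up the obstruction theory. Section~\ref{ss:james} shows that the obstructions vanish on suitable multiples, and Section~\ref{ss:proof} deduces Theorem~\ref{intro:smoothing}.

\subsection{The Chern class map}
\label{ss:chern}
A \emph{space} is a simplicial presheaf on smooth $k_0$-schemes, and sheaves are taken in the Nisnevich topology. We write $[\cX,\cY]$ for morphisms in the pointed $\aone$-homotopy category \cite{MV}. For pointed spaces $\cX,\cY$ and a strictly $\aone$-invariant sheaf $\bM$, set
\[
[\cX,\cY]_B:=[B_+\wedge\cX,\cY],\qquad H^q_B(\cX,\bM):=[\cX,K(\bM,q)]_B .
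\]
The second group is the reduced Nisnevich cohomology of $B_+\wedge\cX$. It therefore vanishes if $\cX$ has $q$-connected stalks. An element of $[\cX,\cY]$ and its image in $[\cX,\cY]_B$ are given the same name.

We use Morel's theorem that abelian $\aone$-homotopy sheaves in positive degrees are strictly $\aone$-invariant. Sections of such a sheaf over an irreducible smooth scheme inject into the stalk at the generic point (\cite[Chapters 5 and 6]{Morel}; see also \cite{HK} for finite fields). We also use affine representability: for a smooth affine $k_0$-scheme $Y$, the set $[Y_+,\op{BGL}_n]$ is the set of isomorphism classes of rank $n$ vector bundles on $Y$ \cite[Theorem 1]{AHW}.

\subsubsection*{The homotopy fiber}
Let $\cE$ be an $\aone$-fibrant model of $\op{BSL}_n$. The universal Chern classes define a map
\[
c=(c_2,\ldots,c_n):\cE\longrightarrow\cK=\cK_n:=\prod_{i=2}^nK(\Z(i),2i).
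\]
For $\cK$ we take a fibrant model that is a presheaf of simplicial abelian groups. Both $\cE$ and $\cK$ are $\aone$-simply connected. Hence the homotopy fiber of $c$ is connected and has abelian $\pi_1$. Write $\bM_j$, $j\ge1$, for its homotopy sheaves.

The next result is the main external input. In the reference, $\A^n\smallsetminus0$ is replaced by an $\aone$-weakly equivalent quadric. Both spaces are $\aone$-simple, so the rational equivalence asserted there has the following meaning.

\begin{thm}[{\cite[Theorem 5(1)]{AFH}}]
\label{thm:AFH}
Over a field that is not formally real, and for $n\ge 2$, the fundamental class $\A^n\smallsetminus0\to K(\Z(n),2n-1)$ induces an isomorphism on $\pi_j^{\aone}(-)\otimes\Q$ for every $j\ge1$.
\end{thm}

\begin{prop}
\label{prop:torsion}
If $U$ is a smooth $k_0$-scheme that admits a morphism to $B$, then $\bM_j(U)$ is a torsion group for all $j\ge1$.
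\end{prop}

\begin{proof}
We may assume that $U$ is irreducible. Its function field $L$ is not formally real, and $\bM_j(U)\subset\bM_j(L)$. By the long exact homotopy sequence, it suffices to show that $c$ induces isomorphisms on $\pi_*^{\aone}(-)(L)\otimes\Q$.

The fundamental class of $\A^n\smallsetminus0$ has this property. If $k_0$ is finite, this is Theorem~\ref{thm:AFH} over $k_0$. If $k_0=\Q$, it is Theorem~\ref{thm:AFH} over $L$, because $\aone$-homotopy sheaves and motivic cohomology are compatible with essentially smooth base change \cite[Appendix A]{Hoyois}.

Now induct on $n$, starting from $\op{BSL}_1=\cK_1=\ast$. The complement of the zero section in the universal bundle over $\op{BSL}_n$ is $\aone$-weakly equivalent to $\op{BSL}_{n-1}$. This gives the standard $\aone$-fiber sequence in the first row of the diagram
\[
\begin{array}{ccccc}
\A^n\smallsetminus0&\longrightarrow&\op{BSL}_{n-1}&\longrightarrow&\op{BSL}_n\\
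\downarrow&&\downarrow&&\downarrow\\
K(\Z(n),2n-1)&\longrightarrow&\cK_{n-1}&\xrightarrow{(\mathrm{id},0)}&\cK_{n-1}\times K(\Z(n),2n).
\end{array}
\]
The middle and right vertical maps are the Chern class maps. The Thom class of the universal bundle restricts to $c_n$ on the zero section. It thus provides a null-homotopy of $c_n$ on $\op{BSL}_{n-1}$, which makes the right square commute.

The induced map of fibers is adjoint to the restriction of the Thom class to $\A^n/(\A^n\smallsetminus0)$. Up to sign it is therefore the fundamental class, and the five lemma completes the induction.
\end{proof}

\subsubsection*{The Moore--Postnikov tower}
Since $\cE$ and $\cK$ are simply connected, the Moore--Postnikov tower of $c$ is a tower of principal fibrations (see \cite[Appendix B]{Morel} and \cite[\S 6.1]{AF}). That is, $\cE$ is the homotopy limit of fibrations
\[
\cdots\longrightarrow\cE_2\longrightarrow\cE_1\longrightarrow\cE_0=\cK,
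\]
and $\cE_j$ is the homotopy fiber of a map $\theta_j:\cE_{j-1}\to K(\bM_j,j+1)$.

Call a space \emph{finite} if it is $\aone$-weakly equivalent to a space built from smooth schemes by finitely many homotopy pushouts. Products of finite spaces are finite, and so are smash products and cofibers of finite pointed spaces.

\begin{lem}
\label{lem:finite}
Let $\cX$ be a finite pointed space.
\begin{enumerate}[noitemsep,topsep=1pt]
\item The groups $H^q_B(\cX,\bM_j)$ are torsion.
\item For all sufficiently large $j$, the map $[\cX,\cE]_B\to[\cX,\cE_j]_B$ is bijective.
\end{enumerate}
\end{lem}

\begin{proof}
Let $U$ be a smooth scheme. By Proposition~\ref{prop:torsion}, $\bM_j$ restricts to a torsion sheaf on the small Nisnevich site of $B\times U$. Cohomology on this site commutes with filtered colimits, so $H^q(B\times U,\bM_j)$ is torsion. It vanishes for $q>\dim(B\times U)$.

Mayer--Vietoris sequences now give (1). They also give an integer $e$, independent of $j$, such that $H^q_B(\cX,\bM_j)=0$ for $q>e$. The space of pointed maps from $B_+\wedge\cX$ to $K(\bM_j,j+1)$ is thus $(j-e)$-connected. So the connectivity of the maps in the tower $\op{Map}_*(B_+\wedge\cX,\cE_j)$ tends to infinity, which proves (2).
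\end{proof}

\subsection{Reduced products and obstructions}
\label{ss:james}
Let $\cX$ be a finite, $\aone$-connected pointed space. After an $\aone$-fibrant replacement we may assume that its stalks are connected. The stalks of $\cX^{\wedge a}$ are then $(a-1)$-connected.

Write $J(\cX)$ for the reduced product \cite{James}, i.e., the sectionwise free monoid on $\cX$ with the base point as identity. Let $J_r(\cX)$ be the subspace of words of length at most $r$. It is obtained from $J_{r-1}(\cX)$ by attaching $\cX^r$ along the union of its coordinate faces. Hence $J_r(\cX)$ is finite and connected, and $J_r(\cX)/J_{r-1}(\cX)=\cX^{\wedge r}$. In particular, $J(\cX)/J_r(\cX)$ has $r$-connected stalks.

For $t\ge1$, let $\delta_t:\cX\to J(\cX)$ be the map $x\mapsto x^t$. A pointed map $\alpha:\cX\to\cK$ extends to a map of monoids $\alpha^J:J(\cX)\to\cK$, and
\[
\alpha^J\circ\delta_t=t\alpha .
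\]

\begin{lem}
\label{lem:polynomial}
For any $o\in H^q_B(J(\cX),\bM_j)$, there is an integer $t\ge1$ with $\delta_t^*o=0$.
\end{lem}

\begin{proof}
Abbreviate $H^q_B(-,\bM_j)$ to $H(-)$, and let $\mu_t:\cX^t\to J(\cX)$ be multiplication. For a non-empty subset $S\subset\{1,\ldots,t\}$, let $p_S:\cX^t\to\cX^{\wedge|S|}$ be the projection to the smash product of the factors in $S$, taken in their natural order. By the stable splitting of a product, the maps $p_S^*$ give an isomorphism
\[
\bigoplus_SH(\cX^{\wedge|S|})\cong H(\cX^t).
\]
Write $\mu_t^*o=\sum_Sp_S^*o_{t,S}$, and put $o_a=o_{a,\{1,\ldots,a\}}$.

Let $S$ have $a$ elements, and let $i_S:\cX^a\to\cX^t$ insert the base point in the positions outside $S$. Then $\mu_t\circ i_S=\mu_a$, and $p_{S'}\circ i_S$ is constant unless $S'\subset S$. Comparing top components gives $o_{t,S}=o_a$.

Now $\delta_t$ is the composite of the diagonal with $\mu_t$. Writing $\Delta_a:\cX\to\cX^{\wedge a}$ for the reduced diagonal, we obtain
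\[
\delta_t^*o=\sum_{a\ge1}\binom ta\Delta_a^*o_a .
\]
By connectivity, $o_a=0$ for $a>q$. By Lemma~\ref{lem:finite}(1), some $N\ge1$ kills $o_1,\ldots,o_q$. If $t=N\cdot q!$, then $\binom ta=\frac ta\binom{t-1}{a-1}$ is divisible by $N$ for $1\le a\le q$, so $\delta_t^*o=0$.
\end{proof}

\begin{prop}
\label{prop:lifting}
Let $\cX$ be a finite, $\aone$-connected pointed space, and let $\alpha:\cX\to\cK$ be a pointed map.
\begin{enumerate}[noitemsep,topsep=1pt]
\item For every $j\ge0$, some positive multiple of $\alpha^J$ lifts to $[J(\cX),\cE_j]_B$.
\item Some positive multiple of $\alpha$ lifts to $[\cX,\cE]_B$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $(\mathrm P_j)$ be the statement that, for \emph{all} pairs $(\cX,\alpha)$ as above, some positive multiple of $\alpha$ lifts to $[\cX,\cE_j]_B$. The statement $(\mathrm P_0)$ is trivial. Assume $(\mathrm P_j)$. We prove (1) for this $j$, and then $(\mathrm P_{j+1})$.

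Put $r=j+1$, and apply $(\mathrm P_j)$ to the restriction of $\alpha^J$ to $J_r(\cX)$. We obtain $m\ge1$ and a lift of $m\alpha^J$ to $\cE_j$ over $B_+\wedge J_r(\cX)$. The successive obstructions to extending this lift over $B_+\wedge J(\cX)$ lie in the groups
\[
H^{i+1}_B(J(\cX)/J_r(\cX),\bM_i),\qquad1\le i\le j.
\]
These vanish because $i+1\le r$. So $m\alpha^J$ has a lift $\lambda\in[J(\cX),\cE_j]_B$, which is (1).

Apply Lemma~\ref{lem:polynomial} to $o=\theta_{j+1}\circ\lambda\in H^{j+2}_B(J(\cX),\bM_{j+1})$. For the resulting $t$, the class $\delta_t^*\lambda\in[\cX,\cE_j]_B$ is a lift of $tm\alpha$. The obstruction to lifting it to $\cE_{j+1}$ is $\delta_t^*o=0$. This proves $(\mathrm P_{j+1})$.

Finally, (2) follows from $(\mathrm P_j)$ for large $j$ and Lemma~\ref{lem:finite}(2).
\end{proof}

\subsection{Proof of Theorem~\ref{intro:smoothing}}
\label{ss:proof}
Let $T$ be the $k_0$-scheme of idempotent $2d\times2d$ matrices of rank $d$, pointed by the standard projector. It is the smooth affine homogeneous space $\op{GL}_{2d}/(\op{GL}_d\times\op{GL}_d)$. The image of the universal idempotent is a rank $d$ bundle $\gamma$ on $T$.

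Over a local ring, every point of $T$ is conjugate to the base point by a product of elementary matrices. Since $T\to\pi_0^{\aone}(T)$ is an epimorphism of sheaves, $T$ is $\aone$-connected. We apply Proposition~\ref{prop:lifting} to a power of $T$.

\begin{thm}
\label{thm:smoothing}
Fix $d\ge n\ge2$. There is an integer $m_n>0$, depending only on $B$, $d$ and $n$, with the following property. Let $k$ be a field containing $k_0$, and let $X$ be a smooth affine $k$-scheme of pure dimension $d$ that admits a morphism of schemes to $B$.
\begin{enumerate}[noitemsep,topsep=1pt]
\item Given $\alpha_i\in CH^i(X)$ for $2\le i\le n$, there is a rank $n$ bundle $V$ on $X$ with trivial determinant and $c_i(V)=m_n\alpha_i$.
\item If $k$ is infinite and $\alpha\in CH^n(X)$, then $m_n\alpha=[Z]$ for a smooth closed subscheme $Z\subset X$ that is empty or of pure codimension $n$.
\end{enumerate}
\end{thm}

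\begin{proof}
We first treat the universal case. Let $\gamma_2,\ldots,\gamma_n$ be the pullbacks of $\gamma$ along the projections of $T^{n-1}$. The classes $c_i(\gamma_i)$ define a pointed map $T^{n-1}\to\cK$. By Proposition~\ref{prop:lifting}(2), its $m$-th multiple lifts to $B_+\wedge T^{n-1}\to\cE$ for some $m\ge1$. By affine representability, there is then a rank $n$ bundle $W$ on $B\times T^{n-1}$ with trivial determinant such that
\[
c_i(W)=m\,c_i(\gamma_i)\quad\text{in }CH^i(B\times T^{n-1}),\qquad2\le i\le n.
\]
These identities persist after extending scalars to $k$. Put $m_n=m\,(n-1)!$.

Now consider $X$. If $Z\subset X$ is an integral closed subscheme of codimension $i$, then the class $[\cO_Z]\in K_0(X)$ has $c_l=0$ for $0<l<i$ and $c_i=(-1)^{i-1}(i-1)!\,[Z]$ \cite[\S 15.3]{Fulton}. By the Whitney formula, $(n-1)!\,\alpha_i$ is therefore $c_i$ of an element of $K_0(X)$. As $X$ is affine, it is $c_i(V_i)$ for a vector bundle $V_i$.

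By Serre's splitting theorem we may take $V_i$ of rank $d$, and by Forster's bound it is then generated by $2d$ sections. So $V_i$ is the pullback of $\gamma$ along a morphism $X\to T$. These morphisms, together with $X\to B$, define a $k$-morphism $X\to(B\times T^{n-1})_k$. The pullback $V$ of $W$ satisfies (1).

For (2), choose $V$ with $c_n(V)=m_n\alpha$. By Lemma~\ref{lem:bertini} below, $V$ has a section transverse to the zero section. Its zero scheme is smooth and has class $c_n(V)$ \cite[\S 14.1]{Fulton}.
\end{proof}

Theorem~\ref{intro:smoothing} follows with $m=m_2\cdots m_d$, by applying Theorem~\ref{thm:smoothing} to the classes $(m/m_n)\alpha_i$. Divisors are covered by the next lemma alone.

\begin{lem}
\label{lem:bertini}
Let $X$ be a smooth affine scheme of pure dimension $d$ over an infinite field $k$. Every vector bundle $V$ of rank $r\le d$ on $X$ has a section transverse to the zero section.
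\end{lem}

\begin{proof}
Take finitely many sections generating $V$, together with their products with a finite set of algebra generators of $\cO(X)$. Their span $\Gamma$ surjects onto the $1$-jets of $V$ at every point $x\in X(\bar k)$. The sections that vanish at $x$ and have non-surjective derivative there thus form a subset of $\Gamma_{\bar k}$ of codimension $r+(d-r+1)=d+1$. The union of these subsets over all $x$ is not dense. Since $k$ is infinite, some element of $\Gamma$ lies outside it.
\end{proof}

\section{Applications}
We now use Proposition~\ref{prop:lifting} to prove Theorem~\ref{intro:stci}, and then give the two real counterexamples. We keep the notation of the previous section.

\subsection{Set-theoretic complete intersections}
Consider the smooth affine quadrics
\[
\op{Q}_{2n-1}:\ \sum_{i=1}^na_ib_i=1,\qquad\op{Q}_{2n}:\ \sum_{i=1}^nx_iy_i=z(1-z)
\]
over $k_0$. We point the first by $a=b=(1,0,\ldots,0)$. Projection to $a$ is an $\aone$-weak equivalence $\op{Q}_{2n-1}\to\A^n\smallsetminus0$, so
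\[
\Sigma:=S^1\wedge\op{Q}_{2n-1}\simeq S^n\wedge{\mathbb G}_m^{\wedge n}.
\]
Since $n\ge2$, pointed homotopy classes of maps out of $\Sigma$ form abelian groups.

\subsubsection*{Maps that factor through a sphere}

\begin{prop}
\label{prop:sphere}
Let $Y$ be a smooth $k_0$-scheme, $\varphi\in[Y_+,\Sigma]$ and $\beta\in[\Sigma,\cE]$. If $c\circ\beta\circ\varphi$ is torsion in $[Y_+,\cK]$, then $(t\beta)\circ\varphi$ is trivial in $[Y_+,\cE]_B$ for some $t\ge1$.
\end{prop}

\begin{proof}
Let $\iota:\Sigma\to\cC$ be the inclusion into the mapping cone of $\varphi$. The space $\cC$ is finite and $\aone$-connected. Choose $N\ge1$ killing $c\beta\varphi$. Then $N(c\beta)=\alpha\circ\iota$ for some $\alpha:\cC\to\cK$.

By Lemma~\ref{lem:finite}(2), choose $j$ such that $[Y_+,\cE]_B\to[Y_+,\cE_j]_B$ is bijective. By Proposition~\ref{prop:lifting}(1), some $m\alpha^J$ with $m\ge 1$ has a lift $\lambda\in[J(\cC),\cE_j]_B$. For $u\ge1$, put
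\[
b_u=(\delta_u\iota)^*\lambda\in G:=[\Sigma,\cE_j]_B.
\]
Each $\varphi^*b_u$ is trivial, because $\iota\varphi$ is.

The element $\delta_u\iota$ is the $u$-th power of $\delta_1\iota$ for the multiplication on $[\Sigma,J(\cC)]$ induced by $J(\cC)$. By the Eckmann--Hilton argument, this multiplication agrees with the addition induced by the suspension $\Sigma$. Composition with $\lambda$ preserves the latter, so $b_u=ub_1$.

The homomorphism $G\to[\Sigma,\cK]_B$ sends both $b_1$ and the image of $mN\beta$ to $mN(c\beta)$. Its kernel has a finite filtration by subquotients of the groups $H^i_B(\Sigma,\bM_i)$, $1\le i\le j$, so it is torsion by Lemma~\ref{lem:finite}(1). Hence, for some $u\ge1$, the image of $umN\beta$ in $G$ is $ub_1=b_u$. It follows that $(umN\beta)\circ\varphi$ is trivial in $[Y_+,\cE_j]_B$, and therefore in $[Y_+,\cE]_B$.
\end{proof}

\subsubsection*{Boraty\'nski's modules}
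We recall the construction of \cite{Boratynski} in its universal form; compare the clutching construction in \cite{ADF}. By Suslin's theorem \cite{Suslin}, there is a morphism $\sigma:\op{Q}_{2n-1}\to\op{SL}_n$ with first row $(a_1^{(n-1)!},a_2,\ldots,a_n)$. Multiplying on the left by the inverse of its value at the base point, we may assume that $\sigma$ is pointed. For $j\ge1$, define a pointed endomorphism of $\op{Q}_{2n-1}$ by
\[
\nu_j(a,b)=\big((a_1^j,a_2,\ldots,a_n),\,(b_1^j,wb_2,\ldots,wb_n)\big),\qquad w=\sum_{l=0}^{j-1}(a_1b_1)^l.
\]
Let $\beta_j\in[\Sigma,\cE]$ be adjoint to $\sigma\circ\nu_j$.

The suspension of $\nu_j$ is the smash product of an identity map with the $j$-th power map of ${\mathbb G}_m$. Under Morel's isomorphism $[\Sigma,\Sigma]\cong GW(k_0)$, it corresponds to $\sum_{l=0}^{j-1}\langle(-1)^l\rangle$ \cite[Corollary 6.43 and Lemma 3.14]{Morel}. For $j=2t$ this is $t(\langle1\rangle+\langle-1\rangle)$. Consequently,
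\begin{equation}
\label{eq:multiple}
\beta_{2t}=t\beta_2 .
\end{equation}

The open sets $D(1-z)$ and $D(z)$ cover $\op{Q}_{2n}$. Their intersection maps to $\op{Q}_{2n-1}$ by $a=x$, $b=y/(z(1-z))$. Since $\op{Q}_{2n}$ is the homotopy pushout of this cover, we get a map $\varphi_0:(\op{Q}_{2n})_+\to\Sigma$.

Let $P_j$ be the bundle obtained from trivial rank $n$ bundles on the two open sets by identifying a column $v$ over $D(1-z)$ with $(\sigma\nu_j)v$ over $D(z)$. With the suspension coordinate suitably oriented, $P_j$ is classified by $\beta_j\circ\varphi_0$. The rows $(x_1^{j(n-1)!},x_2,\ldots,x_n)$ on $D(1-z)$ and $(1,0,\ldots,0)$ on $D(z)$ glue to a linear form
\[
\ell_j:P_j\longrightarrow\cO .
\]
Its zero set is $Z_0:=V(x_1,\ldots,x_n,z)\cong\A^n$. On $D(1-z)$, the ideal of $Z_0$ is generated by the regular sequence $x_1,\ldots,x_n$. Therefore
\begin{equation}
\label{eq:chern}
c_n(P_j)=(-1)^nj\,(n-1)!\,[Z_0],\qquad c_i(P_j)=0\quad(0<i<n).
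\end{equation}
The second formula holds because $\Sigma$ has no reduced motivic cohomology in weights less than $n$.

\subsubsection*{Proof of Theorem~\ref{intro:stci}}
Let $A$ be a Noetherian $k_0$-algebra, and let $I$ be an ideal with $I=(x_1,\ldots,x_n)+I^2$. As in \cite{MohanKumar}, Nakayama's lemma gives $z\in I$ with $(1-z)I\subset(x_1,\ldots,x_n)$. Then $I=(x_1,\ldots,x_n,z)$, and $z(1-z)=\sum x_iy_i$ for some $y_i\in A$. We thus obtain a morphism
\[
f:\Spec A\longrightarrow\op{Q}_{2n}\quad\text{with}\quad f^{-1}(Z_0)=\Spec A/I.
\]
Put $\kappa=f^*[\cO_{Z_0}]\in K_0(A)$.

The derived pullback of $\cO_{Z_0}$ is zero on $D(z)$, and is the Koszul complex of $x_1,\ldots,x_n$ on $D(1-z)$. If $I$ is a local complete intersection of height $n$, this Koszul complex resolves $A/I$ there, so $\kappa=[A/I]$. Theorem~\ref{intro:stci} is therefore a special case of the following result.

\begin{thm}
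\label{thm:stci}
Let $A$ be a non-real Noetherian ring, and let $I$ be an ideal such that $I/I^2$ is generated by $n\ge2$ elements. If the class $\kappa$ attached to some choice of $f$ is torsion, then $I$ has the same radical as an ideal generated by $n$ elements.
\end{thm}

\begin{proof}
Choose $B$ so that $\Spec A$ maps to $B$. Write $[\cO_{Z_0}]=[F]-[\cO^r]$ in $K_0(\op{Q}_{2n})$, where $F$ is a vector bundle of rank $r$. Since $\kappa$ is torsion, there are $e\ge1$ and $l\ge0$ such that $F':=F^{\oplus e}\oplus\cO^l$ has free pullback to $\Spec A$.

Let $p:Y\to\op{Q}_{2n}$ be the frame bundle of $F'$. It is a smooth affine $k_0$-scheme, and $f$ factors through $B\times Y$.

The bundle $p^*F'$ is trivial, so $p^*[\cO_{Z_0}]$ is torsion in $K_0(Y)$. The normal bundle of $Z_0$ is trivial, so Grothendieck--Riemann--Roch gives
\begin{equation}
\label{eq:ch}
\op{ch}(\cO_{Z_0})=[Z_0].
\end{equation}
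Hence $p^*[Z_0]$ is torsion in $CH^n(Y)$. By \eqref{eq:chern}, all the Chern classes of $p^*P_2$ are torsion.

We may now apply Proposition~\ref{prop:sphere} to $\beta_2$ and $\varphi=\varphi_0\circ p$. In view of \eqref{eq:multiple}, there is $t\ge1$ such that the classifying map of $P_{2t}$ becomes trivial on $B\times Y$. By affine representability, $P_{2t}$ becomes free on $B\times Y$, and so $f^*P_{2t}\cong A^n$. The image of $f^*\ell_{2t}$ is then an ideal with $n$ generators whose zero set is $V(I)$.
\end{proof}

In particular, suppose that every class of rank $0$ in $K_0(A)$ is torsion. Then the conclusion holds for every ideal such that $I/I^2$ has $n\ge 2$ generators, whether or not stably free $A$-modules are free. In the smooth case there is also a converse.

\begin{cor}
\label{cor:criterion}
Let $X$ be a smooth affine $k$-scheme with non-real coordinate ring. Let $Z\subset X$ be a smooth closed subscheme of pure codimension $n\ge2$, with trivial normal bundle and connected components $Z_1,\ldots,Z_r$. Then $Z$ is the zero set of $n$ regular functions if and only if $\sum m_a[Z_a]=0$ in $CH^n(X)$ for some positive integers $m_a$.
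\end{cor}

\begin{proof}
If $n$ functions have zero set $Z$, they form a regular section of $\cO^n$. The cycle of its zero scheme is a positive combination of all the $Z_a$, and its class is $c_n(\cO^n)=0$.

Conversely, let $I_a$ be the ideal of $Z_a$, and let $g_1,\ldots,g_n\in I_a$ lift a basis of $I_a/I_a^2$. The ideal $I'_a=I_a^{m_a}+(g_2,\ldots,g_n)$ has zero set $Z_a$, and near $Z_a$ it is generated by $g_1^{m_a},g_2,\ldots,g_n$. Thus $I=\prod_aI'_a$ is a local complete intersection ideal with free conormal module, and its cycle is $\sum m_a[Z_a]$.

Let $f:X\to(\op{Q}_{2n})_k$ be attached to $I$. By \eqref{eq:ch}, we have $\op{ch}(\kappa)=f^*[Z_0]=\sum m_a[Z_a]=0$. The Chern character is injective on $K_0(X)\otimes\Q$, so $\kappa$ is torsion and Theorem~\ref{thm:stci} applies.
\end{proof}

\begin{rem}
The torsion hypothesis cannot be dropped, even for $n=2$, although a statement without it appears in the preprint \cite{MZ}. Indeed, $Z_0$ has trivial normal bundle, but its class generates $CH^n(\op{Q}_{2n})\cong\Z$ (see \cite{ADF}).
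\end{rem}

\subsection{Varieties with real points}
\label{ss:real}
The next two results show that non-reality cannot be omitted from Theorem~\ref{intro:smoothing}(1) or from Theorem~\ref{intro:stci}.

\begin{prop}
Let $X$ be the real quadric $x_1^2+\cdots+x_5^2=1$. There is a class in $CH^2(X)$ no non-zero multiple of which is the second Chern class of a rank $2$ bundle.
\end{prop}

\begin{proof}
The plane $x_1+ix_2=x_3+ix_4=x_5-1=0$ in $X_\C$ meets $X(\R)=S^4$ transversally in one point. So does its conjugate, with the same sign. The pushforward of this plane to $X$ is therefore a class whose image in $H^4(X(\C),\Z)$ takes the value $\pm2$ on $S^4$.

If $V$ is a rank $2$ bundle on $X$, then $V(\C)|_{S^4}$ is the complexification of a real plane bundle on $S^4$. Every such bundle is trivial, since $\pi_3(O(2))=0$. So $c_2(V)$ takes the value $0$ on $S^4$.
\end{proof}

\begin{prop}
Let $X=\Spec\R[x_1,\ldots,x_4,t,(t^2-1)^{-1}]/(\sum x_j^2-1)$. There is a smooth irreducible surface $Z\subset X$, with trivial normal bundle and $[\cO_Z]=0$ in $K_0(X)$, that is not a set-theoretic complete intersection.
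\end{prop}

\begin{proof}
Let $Z'\subset X_\C$ be the zero scheme of
\[
g=\big(x_1+ix_2,\ x_3+i(x_4-t)\big).
\]
The functions $x_1-ix_2$ and $t$ identify $Z'$ with $\A^1\times(\A^1\smallsetminus\{0,\pm1\})$. Let $\bar Z'$ be the zero scheme of the conjugate pair $\bar g$. It is disjoint from $Z'$, since a common point would have $t=x_4=\pm1$.

Hence the finite \'etale map $X_\C\to X$ sends $Z'$ isomorphically onto a closed subscheme $Z$ with no real points. The normal bundle of $Z$ is that of $Z'$, so it is trivial. The class $[\cO_Z]$ is the pushforward of $[\cO_{Z'}]=0$.

Choose a path $\omega$ from $0$ to $2$ in $\C\smallsetminus\{\pm1\}$. The chain $W=S^3\times\omega$ in $X(\C)$ has boundary in $X(\R)$. Let $h$ be any pair of regular functions on $X_\C$ whose zero scheme $V(h)$ has codimension $2$ and misses $\partial W$. For $\tau=0,2$, write $\deg_\tau h$ for the degree of $h/|h|:S^3\times\{\tau\}\to S^3$. With a suitable orientation of $W$, independent of $h$, the intersection number of $W$ with $V(h)$ is
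\[
W\cdot[V(h)]=\deg_0h-\deg_2h .
\]
On $S^3\times\{\tau\}$, the maps $g$ and $\bar g$ are $(x_1,x_2,x_3,x_4-\tau)$ and $(x_1,-x_2,x_3,\tau-x_4)$. Both have $\deg_0=1$ and $\deg_2=0$. Thus $W\cdot[Z']=W\cdot[\bar Z']=1$.

Suppose that $Z$ is the zero set of a pair $h$ of real regular functions. Then $[V(h)]=a[Z']+b[\bar Z']$ with $a,b>0$, so $W\cdot[V(h)]>0$. But $h$ maps $X(\R)$ into $\R^2$, which forces $\deg_0h=\deg_2h=0$. This is a contradiction.
\end{proof}

\end{document}
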